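\documentclass[10pt, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{paralist}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dn}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\ent}{\mathcal{E}}
\newcommand{\lyp}{\mathcal{L}}
\newcommand{\dsp}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cl}{\overline{B}}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{coro}[definition]{Corollary}

\begin{document}

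\begin{abstract}
We consider the aggregation-diffusion equation with degenerate diffusion on $\Rd$, $d\ge2$. It describes a population that is held together only by the mutual attraction of its members. The main example is the planar Keller-Segel model with porous medium diffusion, for which convergence to equilibrium is known, but no rate has been available without radial symmetry.

We prove that the support of a solution stays in a fixed ball, and that the solution converges exponentially fast to a stationary state, as does its free boundary. The data are bounded and compactly supported, with no assumption of symmetry or smallness. The result holds for the planar Keller-Segel model with any diffusion exponent $m>1$, and for a wide class of attractive potentials of at least logarithmic growth in any dimension if $m\ge2$. The optimal rate is the spectral gap of the linearized equation. For weakly confining potentials we obtain local exponential stability.
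\end{abstract}

\title[Convergence to equilibrium]{Exponential convergence to equilibrium in aggregation-diffusion equations with degenerate diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{The equation and its variational structure}
The subject of this paper is the speed at which nonnegative solutions of
\begin{align}
\label{eq:pde}
\partial_t\rho=\Delta\rho^m+\dv(\rho\,\nabla W*\rho),\qquad \rho(0,\cdot)=\rho_0,
\end{align}
on $[0,\infty)\times\Rd$ approach equilibrium. Throughout, $d\ge2$ and $m>1$, and $\rho_0\ge0$ is bounded and compactly supported, with mass $M>0$.

The \emph{interaction potential} $W(x)=W(|x|)$ is always assumed to be of class $C^1$ away from the origin, attractive, and at most as singular as the Newtonian potential:
\begin{align}
\label{eq:attr}
0<W'(r)\le C_W(1+r^{1-d})\quad\text{for all $r>0$}.
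\end{align}
Two further hypotheses are imposed where stated. The first is the \emph{confinement condition}
\begin{align}
\label{eq:conf}
\liminf_{r\to\infty}rW'(r)>0.
\end{align}
The second is that one of the following alternatives holds:
\begin{align}
&m\ge2&&\text{(general potentials)},\label{eq:caseA}\\
&W'(r)=\kappa r^{k-1},\quad \kappa>0,\quad 2-d\le k\le1,\quad d(m-1)+k>0&&\text{(power laws)}.\label{eq:caseB}
\end{align}
The planar Keller-Segel model, with $d=2$ and $W=\frac1{2\pi}\log|x|$, satisfies \eqref{eq:conf} and \eqref{eq:caseB} for all $m>1$.

Formally, \eqref{eq:pde} is the gradient flow of the entropy
\begin{align*}
\calH(\rho):=\frac1{m-1}\int_\Rd\rho^m\dd x+\frac12\int_\Rd\rho\,W*\rho\dd x
\end{align*}
in the $L^2$-Wasserstein distance $\W_2$ between measures of mass $M$. In general $\calH$ is convex neither along geodesics nor along line segments, so the theory of contractive flows \cite{AGS} gives no rate. Linearization is delicate as well: the stationary states have compact support, and the equation degenerates on a free boundary whose regularity is not known.

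\subsection{Statement of the main results}
By a \emph{solution} we mean a globally bounded weak solution, see Definition \ref{def:sol}. A \emph{stationary state} is a continuous, compactly supported density $\rho_\infty$ of mass $M$ with $\nabla\rho_\infty^m+\rho_\infty\nabla W*\rho_\infty=0$. The centre of mass is conserved, and we place it at the origin for all solutions and stationary states. We write $B_r$ for the open ball of radius $r$ about the origin. Each stationary state is radially symmetric, and its positivity set is a ball $B_R$ \cite{CHVY}.

The first result says that the attraction stops the expansion of the support.

\begin{thm}[Confinement of the support]\label{thm:support}
Assume \eqref{eq:conf}. For every solution $\rho$ to \eqref{eq:pde}, there is an $R_1<\infty$ such that
\begin{align}
\label{eq:bounded}
\supp\rho(t)\subset\cl_{R_1}\quad\text{for all $t\ge0$}.
\end{align}
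\end{thm}

With each stationary state we associate the spectral gap $\Lambda=\Lambda(\rho_\infty)$ of the linearized equation, defined in \eqref{eq:gap}. Its positivity is part of the main theorem.

\begin{thm}[Exponential convergence to equilibrium]\label{thm:convergence}
Assume \eqref{eq:conf}, and either \eqref{eq:caseA} or \eqref{eq:caseB}. For every solution $\rho$ to \eqref{eq:pde}, there is a stationary state $\rho_\infty$ with $\Lambda(\rho_\infty)>0$ such that, for each $\lambda<\Lambda(\rho_\infty)$ and some $C=C(\rho,\lambda)$,
\begin{align}
\label{eq:theclaim}
\W_2(\rho(t),\rho_\infty)+\|\rho(t)-\rho_\infty\|_{L^1}+\big(\calH(\rho(t))-\calH(\rho_\infty)\big)^{1/2}\le Ce^{-\lambda t}\quad\text{for all $t\ge0$}.
\end{align}
Moreover, there are $C,\lambda'>0$ such that for all large $t$,
\begin{align}
\label{eq:theclaim2}
\|\rho(t)-\rho_\infty\|_{L^\infty}\le Ce^{-\lambda't},\qquad B_{R-Ce^{-\lambda't}}\subset\{\rho(t)>0\}\subset B_{R+Ce^{-\lambda't}}.
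\end{align}
Without \eqref{eq:conf}, the same conclusions hold for every solution that satisfies \eqref{eq:bounded}.
\end{thm}

The last theorem needs no confinement condition. It applies in particular to the Keller-Segel model in dimension $d\ge3$ with $m>2-2/d$.

\begin{thm}[Local stability and optimality of the rate]\label{thm:local}
Assume \eqref{eq:caseA} or \eqref{eq:caseB}, and let $\rho_\infty$ be a stationary state.
\begin{enumerate}[(a)]
\item For all $K,R_0>0$, there is a $\delta_0>0$ such that every solution with $\rho\le K$, $\supp\rho_0\subset\cl_{R_0}$ and $\|\rho_0-\rho_\infty\|_{L^1}\le\delta_0$ satisfies \eqref{eq:bounded}--\eqref{eq:theclaim2} with this $\rho_\infty$.
\item For each $\lambda>\Lambda(\rho_\infty)$, there is a solution converging to $\rho_\infty$ for which none of the three terms on the left of \eqref{eq:theclaim} is $O(e^{-\lambda t})$.
\end{enumerate}
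\end{thm}

The proof starts from an idea of Zinsl and Matthes \cite{ZM}, who studied a weakly coupled chemotaxis system with external confinement. They freeze the interaction at the stationary state, and split the entropy into that of a porous medium equation in a fixed potential and a remainder. A preliminary estimate brings every solution into a region where the dissipation of the first part controls the remainder. For \eqref{eq:pde}, the splitting reads
\begin{align}
\label{eq:decompose}
\calH(\rho)-\calH(\rho_\infty)=\lyp(\rho)+\lyp_*(\rho),\qquad \lyp_*(\rho):=\frac12\int_\Rd(\rho-\rho_\infty)\,W*(\rho-\rho_\infty)\dd x,
\end{align}
where the \emph{principal entropy} $\lyp$ belongs to the potential $W*\rho_\infty$.

In \cite{ZM}, the frozen potential is uniformly convex and the remainder carries a small factor. Neither is true here. The potential $W*\rho_\infty$ is not convex in general, and $\lyp_*$ cancels $\lyp$ exactly on translates of $\rho_\infty$. We use the following substitutes.
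\begin{itemize}
\item Convexity is replaced by a nonlinear Hardy inequality (Lemma \ref{lem:hardy}). It shows that $\lyp$ cannot concentrate at the free boundary unless the dissipation is much larger than $\lyp$. One may therefore linearize in the interior of $B_R$ alone, with no information on the shape of $\{\rho>0\}$.
\item Smallness is replaced by compactness of $\lyp_*$ relative to $\lyp$, together with strict positivity of the second variation of $\calH$ modulo translations (Proposition \ref{prop:hessian}).
\item The external confinement is replaced by Theorem \ref{thm:support}. Its proof uses convex test functions, for which the interaction of every pair of points has a favourable sign.
\end{itemize}

The scope of the results is limited in three ways. The constants $C$ come from compactness and are not explicit. If \eqref{eq:conf} fails, we prove \eqref{eq:bounded} only for data close to equilibrium. Finally, for $m<2$ we treat only power laws; for general potentials in that range, stationary states need not even be unique \cite{DYY}.

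\subsection{Modelling background}
If $W$ is the Newtonian potential, then $-W*\rho$ is the concentration of a rapidly diffusing chemical that the cells emit and follow, as in the model of Keller and Segel \cite{KS}. The nonlinear diffusion accounts for the volume occupied by the cells, and it prevents blow-up \cite{Kow,CC}. With other potentials, \eqref{eq:pde} serves as a model for swarms \cite{TBL}, where the compactly supported equilibria represent groups with a sharp edge. In these terms, our theorems say that no part of the population strays arbitrarily far, and that the group assumes its final shape on the time scale $1/\Lambda$.

\subsection{Relation to the existing literature}
A survey of the field is given in \cite{CCY}. The stationary problem is well understood. Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} proved that stationary states are radially decreasing. Uniqueness is known for the Newtonian potential \cite{KY,CCV,CHVY}, and by Delgadino, Yan and Yao \cite{DYY} for general attractive potentials if $m\ge2$.

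Less is known about the dynamics. For the planar Keller-Segel model, convergence of general solutions was proved in \cite{CHVY} by a compactness argument, which gives no rate. Kim and Yao \cite{KY} obtained exponential convergence for \emph{radial} solutions and Newtonian-type potentials from a comparison principle for the mass function. In one dimension, Shu \cite{Shu1} proved equilibration with an explicit rate for weakly confining potentials; see \cite{Shu2} for tightness of radial solutions in the plane. On the torus, exponential convergence to the constant state is studied in \cite{CKY}.

The closest recent work is by Deng \cite{Deng}, who proves sharp exponential convergence in one dimension. The lack of a regularity theory for the free boundary is identified there as the main obstruction in higher dimensions. Our argument needs no such theory. To the best of our knowledge, Theorem \ref{thm:convergence} gives the first rate for non-radial solutions of the planar Keller-Segel model with degenerate diffusion. The bounds on the support of non-radial solutions that we know of depend on time, see e.g.\ \cite{KY,HLP}.

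Several ingredients besides \eqref{eq:decompose} have precedents. Stampacchia's lemma is a familiar tool for supports in degenerate parabolic equations \cite{DGG}. Asymptotically optimal entropy inequalities are derived from a spectral gap in \cite{BBDGV,CD}, where the equilibria are positive everywhere. Nondegeneracy for the Newtonian potential is known from the plasma problem \cite{FW}, and Perron-Frobenius arguments for non-radial modes are standard \cite{Len}. For radial modes, our computation for $m\ge2$ is an infinitesimal counterpart of the interpolation by layers in \cite{DYY}. The use of dilations for power laws parallels the barriers in \cite{KY}.

\subsection{Plan of the paper}
Section \ref{sec:pre} collects the known results that we use. Theorem \ref{thm:support} is proved in Section \ref{sec:support}. Section \ref{sec:stat} deals with the stationary state and its spectral gap. Theorems \ref{thm:convergence} and \ref{thm:local} are proved in Section \ref{sec:conv}. A geometric computation is deferred to Appendix \ref{app:layers}.

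\section{Preliminaries}\label{sec:pre}
Integrals without a domain extend over $\Rd$. We write $A\simeq B$ if the ratio $A/B$ lies between two positive constants.

\subsection{Weak solutions}
\begin{definition}\label{def:sol}
A \emph{solution} to \eqref{eq:pde} is a nonnegative function $\rho\in C([0,\infty);L^1(\Rd))\cap L^\infty((0,\infty)\times\Rd)$, with $\rho^m\in L^2(0,T;W^{1,2}(\Rd))$ for all $T$, that satisfies \eqref{eq:pde} in the sense of distributions and has a compactly supported initial datum.
\end{definition}

The letter $K$ denotes an upper bound for $\rho$. By \eqref{eq:attr}, the drift $\nabla W*\rho$ is bounded in terms of $K$ and $M$. Hence mass and centre of mass are conserved, and the second moment remains finite. For $C^1$ test functions $\chi(t,x)$ with Lipschitz continuous first derivatives, symmetrization gives
\begin{align}
\label{eq:weak}
\frac{\dn}{\dn t}\int\chi\rho\dd x=\int(\partial_t\chi\,\rho+\Delta\chi\,\rho^m)\dd x-\frac12\iint\big(\nabla\chi(x)-\nabla\chi(y)\big)\cdot\nabla W(x-y)\,\rho(x)\rho(y)\dd x\dd y.
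\end{align}
Define the \emph{flux} and the \emph{dissipation} by
\begin{align*}
J(\rho):=\nabla\rho^m+\rho\nabla W*\rho,\qquad \dsp(\rho):=\int_{\{\rho>0\}}\frac{|J(\rho)|^2}{\rho}\dd x,
\end{align*}
with $\dsp(\rho):=\infty$ if $\rho^m\notin W^{1,2}(\Rd)$. The support of a solution is bounded on bounded time intervals, see \eqref{eq:speed} below, and the usual entropy identity holds:
\begin{align}
\label{eq:energy}
\calH(\rho(t))+\int_s^t\dsp(\rho(t'))\dd t'=\calH(\rho(s))\quad\text{for $0\le s\le t$}.
\end{align}
To obtain it, one tests with $\frac m{m-1}\max(\rho,\delta)^{m-1}+W*\rho$, whose first term is a Lipschitz function of $\rho^m$, and lets $\delta\downarrow0$. Since \eqref{eq:pde} is a continuity equation with velocity $-J/\rho$, we also have \cite[Thm. 8.3.1]{AGS}
\begin{align}
\label{eq:length}
\W_2(\rho(s),\rho(t))\le\int_s^t\dsp(\rho(t'))^{1/2}\dd t'.
\end{align}

\subsection{Regularity, symmetry and iteration}
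\begin{thm}[Porous medium equation with bounded drift {\cite{KZ}}, see also \cite{Kow,CC}]\label{thm:drift}
Let $\rho\ge0$ be a weak solution of $\partial_t\rho=\Delta\rho^m+\dv(\rho\mathbf b)$ on $\Rd$ with mass $M$.
\begin{enumerate}[(a)]
\item If $|\mathbf b|\le1$ and $\rho(0)\le1$, then $\rho\le C(m,d,M)$ at all times.
\item If $|\mathbf b|$ and $\rho$ are bounded by $K'$ for $0<t\le1$, then $\|\rho(1)\|_{C^{0,\beta}(\Rd)}\le C$, where $\beta\in(0,1)$ and $C$ depend only on $m$, $d$, $M$ and $K'$.
\end{enumerate}
\end{thm}

Applying (b) to $\rho(t-s+s\,\cdot\,,\sqrt s\,\cdot\,)$ with $s=\min(t,1)$, we find that solutions to \eqref{eq:pde} satisfy
\begin{align}
\label{eq:holder}
|\rho(t,x)-\rho(t,y)|\le C\min(t,1)^{-\beta/2}|x-y|^\beta .
\end{align}

Existence of solutions is needed only for Theorem \ref{thm:local}(b). Under \eqref{eq:caseA} or \eqref{eq:caseB}, the standard approximation \cite{CC,BRB} produces a solution for which $K$ depends only on $M$ and on an upper bound for $\rho_0$. We recall the underlying \textit{a priori} estimate. By (a) and a mass-preserving dilation,
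\begin{align*}
\|\rho\|_{L^\infty}\le C\big(\|\rho_0\|_{L^\infty}+\|\mathbf b\|_{L^\infty}^{d/(d(m-1)+1)}\big),\qquad\text{while}\qquad \|\nabla W*\rho\|_{L^\infty}\le C\big(1+\|\rho\|_{L^\infty}^{(1-k)/d}\big),
\end{align*}
with $k:=2-d$ in case \eqref{eq:caseA}. These inequalities bound $\rho$ because $d(m-1)+k>0$.

\begin{thm}[Radial symmetry {\cite[Thm. 2.2]{CHVY}}]\label{thm:radial}
Every stationary state is radially symmetric and nonincreasing about its centre of mass.
\end{thm}

In \cite{CHVY}, a mild condition on $W$ at infinity is imposed in addition to \eqref{eq:attr}. It is irrelevant for compactly supported states, since $W$ can be modified at large distances.

\begin{lemma}[Stampacchia's lemma {\cite[Lemme 4.1]{Sta}}]\label{lem:stamp}
Let $\theta>0$, and let $\mu\ge0$ be nonincreasing on $[L,\infty)$ with $h^2\mu(s+h)\le A\mu(s)^{1+\theta}$ for all $s\ge L$ and $h>0$. Then $\mu(L+h)=0$ for $h^2=2^{2+2/\theta}A\mu(L)^\theta$.
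\end{lemma}

\section{Confinement of the support}\label{sec:support}
In this section, $\rho$ is a solution with $\rho\le K$. The constants $\theta$, $C$ and $C_0$ depend only on $m$, $d$, $W$, $M$ and $K$.

\subsection{Control on the tails}
\begin{lemma}\label{lem:tail}
There is a $\theta>0$ such that for all $s,t>0$,
\begin{align*}
\int_{|x|>s}\rho(t)^m\dd x\le C(1+t^{-1/2})\bigg(\int_{|x|>s}\rho(t)\dd x\bigg)^{1+\theta}.
\end{align*}
\end{lemma}
\begin{proof}
Let $\mu$ be the mass outside $B_s$, and let $A=\rho(t,x)$ for some $|x|>s$. By \eqref{eq:holder}, $\rho(t)\ge A/2$ on a ball about $x$ of radius $c\min(t,1)^{1/2}A^{1/\beta}$. At least half of this ball lies outside $B_s$, so $A^{1+d/\beta}\le C\min(t,1)^{-d/2}\mu$. Choose $\theta\le1/d$ with $\theta(1+d/\beta)\le m-1$. Since $A\le K$, we get $A^{m-1}\le C(1+t^{-1/2})\mu^\theta$.
\end{proof}

\begin{prop}[Bound on the support]\label{prop:barrier}
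Let $0\le t_0\le t_1$, $L>0$, $v\ge0$ and $\eps>0$. Assume that $\supp\rho(t_0)\subset\cl_{L+v(t_1-t_0)}$. Assume further that for all $t\in[t_0,t_1]$, the mass of $\rho(t)$ outside $B_L$ is at most $\eps$, and
\begin{align}
\label{eq:inward}
\int_{B_L}\frac x{|x|}\cdot\nabla W(x-y)\,\rho(t,y)\dd y\ge v\quad\text{for all $x\in\supp\rho(t)\setminus B_L$}.
\end{align}
Then $\supp\rho(t_1)\subset\cl_{L+h}$, where $h^2=C_0(1+t_1-t_0)\eps^\theta$.
\end{prop}
\begin{proof}
For $s\ge L$, set
\begin{align*}
\chi(t,x):=\big(|x|-s-v(t_1-t)\big)_+^2,\qquad \mu(s):=\sup_{t_0\le t\le t_1}\int_{|x|>s+v(t_1-t)}\rho(t)\dd x.
\end{align*}
The function $\chi$ is convex in $x$ and vanishes on $B_L$. It satisfies $\partial_t\chi=v|\nabla\chi|$ and $0\le\Delta\chi\le2d\,\mathbf 1_{\{\chi>0\}}$.

Since $\nabla W(x-y)$ is a positive multiple of $x-y$, the integrand of the double integral in \eqref{eq:weak} is nonnegative. We keep only the pairs with exactly one point in $B_L$. By \eqref{eq:inward}, the last term in \eqref{eq:weak} is then at most $-v\int|\nabla\chi|\rho\dd x$, which cancels the contribution of $\partial_t\chi$. As $\chi\rho=0$ at time $t_0$, Lemma \ref{lem:tail} yields for every $h>0$ that
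\begin{align*}
h^2\mu(s+h)\le\sup_{t_0\le t\le t_1}\int\chi\rho\dd x\le C(1+t_1-t_0)\,\mu(s)^{1+\theta}.
\end{align*}
Since $\mu(L)\le\eps$, the claim follows from Lemma \ref{lem:stamp}.
\end{proof}

The integrand in \eqref{eq:inward} is nonnegative, so one may always take $v=0$ and $\eps=M$. With $h_0:=(2C_0M^\theta)^{1/2}$, this gives
\begin{align}
\label{eq:speed}
\supp\rho(t_0)\subset\cl_L\quad\Longrightarrow\quad\supp\rho(t)\subset\cl_{L+h_0}\quad\text{for $t_0\le t\le t_0+1$}.
\end{align}
A positive $v$ removes the dependence on the length of the time interval.

\begin{coro}\label{cor:barrier}
Let $0<r_0<L\le R_1$. Assume that for all $t\in[T_0,T_1]$,
\begin{align*}
\supp\rho(t)\subset\cl_{R_1},\qquad\int_{B_{r_0}}\rho(t)\dd x\ge\frac M2,\qquad\int_{|x|>L}\rho(t)\dd x\le\eps,
\end{align*}
and set
\begin{align*}
v:=\frac M2(L-r_0)\min_{L-r_0\le r\le2R_1}\frac{W'(r)}r,\qquad h^2:=C_0\Big(1+\frac{R_1}v\Big)\eps^\theta.
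\end{align*}
Then $\supp\rho(t)\subset\cl_{L+h}$ for $T_0+R_1/v\le t\le T_1$. If $\supp\rho(T_0)\subset\cl_L$, this holds for all $t\in[T_0,T_1]$.
\end{coro}
\begin{proof}
For $L\le|x|\le R_1$ and $|y|<r_0$, we have $\frac x{|x|}\cdot(x-y)\ge L-r_0$ and $L-r_0\le|x-y|\le2R_1$. Thus \eqref{eq:inward} holds. Apply Proposition \ref{prop:barrier} with $t_1=t$ and $t_0=\max(T_0,t-R_1/v)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:support}}
By \eqref{eq:attr} and \eqref{eq:conf}, $rW'(r)\ge c_0>0$ for $r\ge1$. In particular, $W(r)\to\infty$ as $r\to\infty$. The negative part of $W$ is integrable and $\rho\le K$, so \eqref{eq:energy} bounds $\int\rho\,W_+*\rho\dd x$ uniformly in time. For each $t$, choose a point $z(t)$ at which $W_+*\rho(t)$ does not exceed its mean with respect to $\rho(t)$. Then for every $\eps\in(0,M/8]$, there is a radius $r_\eps$, independent of $t$, such that $\rho(t)$ has mass at most $\eps$ outside $z(t)+B_{r_\eps}$.

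Let $\supp\rho_0\subset\cl_{R_0}$ and fix $T>0$. Let $R_1$ be the smallest radius with $\supp\rho(t)\subset\cl_{R_1}$ for all $t\le T$; it is finite by \eqref{eq:speed}. Suppose that
\begin{align}
\label{eq:toolarge}
R_1>\max(4,\,2R_0,\,20r_\eps).
\end{align}
The centre of mass is zero, so the first moment of $\rho(t)$ over $z(t)+B_{r_\eps}$ has modulus at most $\eps R_1$. Hence $|z(t)|\le r_\eps+\eps R_1/(M-\eps)\le r_\eps+R_1/7$, and therefore $z(t)+B_{r_\eps}\subset B_{R_1/4}$.

Corollary \ref{cor:barrier} now applies on $[0,T]$ with $r_0=R_1/4$ and $L=R_1/2$. Here $v\ge Mc_0/(32R_1)$, so $h^2\le CR_1^2\eps^\theta$. Fix $\eps$, independently of $T$, such that $C\eps^\theta\le1/16$. Then $\supp\rho(t)\subset\cl_{3R_1/4}$ for all $t\le T$, contrary to the choice of $R_1$. Thus \eqref{eq:toolarge} fails for every $T$. \qed

\section{The stationary solution}\label{sec:stat}
From now on, we assume \eqref{eq:caseA} or \eqref{eq:caseB}. We fix a stationary state $\rho_\infty$ and write $B:=B_R=\{\rho_\infty>0\}$. Radial functions are identified with their profiles, and constants may depend on $\rho_\infty$.

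\subsection{Properties}
We shall decompose radial functions into indicator functions of balls. Let $r,s>0$ and $z\in\Rd$. If $|r-s|<|z|<r+s$, the spheres $\partial B_r$ and $z+\partial B_s$ meet in the rim of a $(d-1)$-dimensional disc, whose volume we denote by $S(r,s,|z|)$. Otherwise we put $S:=0$. Define the symmetric kernels
\begin{align*}
\Gamma_0(r,s):=\int W'(|z|)\,S(r,s,|z|)\dd z,\qquad\Gamma_1(r,s):=\int W'(|z|)\,S(r,s,|z|)\,\frac{r^2+s^2-|z|^2}{2rs}\dd z.
\end{align*}
The last fraction lies in $(-1,1)$ wherever $S>0$. Since $W'>0$,
\begin{align}
\label{eq:kernels}
|\Gamma_1(r,s)|<\Gamma_0(r,s)\quad\text{for all $r,s>0$}.
\end{align}
The following lemma is proved in Appendix \ref{app:layers}.

\begin{lemma}[Interaction of balls]\label{lem:layers}
\begin{enumerate}[(a)]
\item One has $|\partial B_r|\,(W*\mathbf 1_{B_s})'(r)=\Gamma_0(r,s)$.
\item If $b\in C_c^\infty(\Rd)$ is radial, $\sigma=-\dv(xb)$ and $f(r)=rb'(r)$, then
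\begin{align*}
\int\sigma\,W*\sigma\dd x=-\int_0^\infty\!\!\int_0^\infty\Gamma_1(r,s)f(r)f(s)\dd r\dd s.
\end{align*}
\end{enumerate}
\end{lemma}

The \emph{pressure} of a density $\rho$ is $p:=\frac m{m-1}\rho^{m-1}$. Equivalently, $\rho=c_mp^\alpha$ with $\alpha:=\frac1{m-1}$ and $c_m:=(\frac{m-1}m)^\alpha$. By stationarity, $p_\infty+W*\rho_\infty$ equals a constant $C_\infty$ on $B$. Set
\begin{align*}
U:=C_\infty-W*\rho_\infty\in C^1(\Rd).
\end{align*}
By Theorem \ref{thm:radial}, $\rho_\infty$ is a positive superposition of the functions $\mathbf 1_{B_s}$. So Lemma \ref{lem:layers}(a) shows that $U'(r)<0$ for all $r>0$. It follows that $\rho_\infty=c_mU_+^\alpha$ on $\Rd$, and that $|U(x)|\simeq\big|R-|x|\big|$ on bounded sets.

In particular, $\rho_\infty\in W^{1,1}(\Rd)\cap C^1(B)$, and $\nu:=-\rho_\infty'$ is positive on $(0,R)$. The weight $\omega:=m\rho_\infty^{m-2}$ satisfies $\omega\nabla\rho_\infty=\nabla U$ on $B$, and
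\begin{align}
\label{eq:weights}
\rho_\infty\simeq(R-|x|)^\alpha,\qquad \omega^{-1}\simeq(R-|x|)^{\alpha-1}\in L^1(B).
\end{align}
Lemma \ref{lem:layers}(a) turns the stationary equation into
\begin{align}
\label{eq:balance}
|\partial B_r|\,\omega(r)\nu(r)=\int_0^R\Gamma_0(r,s)\nu(s)\dd s\quad\text{for $0<r<R$}.
\end{align}
For perturbations that extend beyond $B$, we use the weight $g(x):=1+\big|R-|x|\big|^{\alpha-1}$.

\begin{lemma}[Compactness of the interaction]\label{lem:compact}
For every $R_1\ge R$, the maps $\sigma\mapsto W*\sigma$ and $\sigma\mapsto\nabla W*\sigma$ are compact from $L^2(B_{R_1};g^{-1}\dn x)$ to $L^2(B_{R_1};g\dd x)$.
\end{lemma}
\begin{proof}
Both kernels are bounded by $C|x-y|^{1-d}$ on $B_{R_1}\times B_{R_1}$. The integral of $g$ over a ball of radius $\eta\le1$ centred in $B_{R_1}$ is at most $C\eta^{d-1+\min(\alpha,1)}$. Summation over dyadic annuli gives
\begin{align*}
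\sup_{x\in B_{R_1}}\int_{|x-y|<\eta}|x-y|^{1-d}g(y)\dd y\le C\eta^{\min(\alpha,1)}.
\end{align*}
By Schur's test, the part of either operator with $|x-y|<\eta$ has norm at most $C\eta^{\min(\alpha,1)}$. The remaining part has a bounded kernel, and is Hilbert-Schmidt because $g\in L^1(B_{R_1})$.
\end{proof}

\subsection{The second variation}
Let $X$ be the Hilbert space of functions $\sigma$ on $B$, extended by zero, with
\begin{align*}
\|\sigma\|_X^2:=\int_B\omega\sigma^2\dd x<\infty\qquad\text{and}\qquad\int_B\sigma\dd x=0.
\end{align*}
By \eqref{eq:weights}, $X$ embeds into $L^1(B)$ and into $L^2(B;g^{-1}\dn x)$. Let $X_0:=\{\sigma\in X:\int x\sigma\dd x=0\}$. The second variation of $\calH$ at $\rho_\infty$ is the symmetric form
\begin{align*}
Q(\sigma,\tilde\sigma):=\int_B\psi_\sigma\tilde\sigma\dd x,\qquad\text{where}\quad\psi_\sigma:=\omega\sigma+W*\sigma.
\end{align*}
We abbreviate $Q(\sigma):=Q(\sigma,\sigma)$. The translation modes $\tau_i:=-\partial_i\rho_\infty$ belong to $X$ and satisfy $\psi_{\tau_i}=0$ on $B$.

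\begin{prop}[Nondegeneracy]\label{prop:hessian}
There is a $c>0$ such that $Q(\sigma)\ge c\|\sigma\|_X^2$ for all $\sigma\in X_0$.
\end{prop}
\begin{proof}
\emph{Step 1: Odd functions.} Let $\sigma\in X$ be odd under the reflection $y\mapsto\bar y$ in $\{y_1=0\}$. On $B^+:=B\cap\{x_1>0\}$, both $\tau_1$ and the kernel $N(x,y):=W(x-\bar y)-W(x-y)$ are positive. The equation $\psi_{\tau_1}=0$ reads $\omega\tau_1=\int_{B^+}N(\cdot,y)\tau_1(y)\dd y$. Therefore
\begin{align*}
Q(\sigma)&=2\int_{B^+}\omega\sigma^2\dd x-2\int_{B^+}\!\int_{B^+}N(x,y)\sigma(x)\sigma(y)\dd x\dd y\\
&=\int_{B^+}\!\int_{B^+}N(x,y)\tau_1(x)\tau_1(y)\Big(\frac{\sigma(x)}{\tau_1(x)}-\frac{\sigma(y)}{\tau_1(y)}\Big)^2\dd x\dd y.
\end{align*}
So $Q(\sigma)>0$ unless $\sigma$ is a multiple of $\tau_1$. The analogous statement holds for every hyperplane through the origin.

\emph{Step 2: Radial functions in case \eqref{eq:caseA}.} A radial $\sigma\in X$ can be written as $\sigma=-\dv(xb)=-(f+db)$, where
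\begin{align*}
b(r):=-r^{-d}\int_0^r\sigma(s)s^{d-1}\dd s,\qquad f(r):=rb'(r).
\end{align*}
Assume first that $\sigma\in C_c^\infty(B)$, so that also $b\in C_c^\infty(B)$. We have $\sigma^2=f^2+d\,r^{1-d}(r^db^2)'$. Since $m\ge2$, the weight $\omega$ is nonincreasing, and so $\int_0^R\omega\,(r^db^2)'\dd r\ge0$. Together with \eqref{eq:balance}, this gives
\begin{align*}
\int_B\omega\sigma^2\dd x\ge\int_0^R|\partial B_r|\,\omega f^2\dd r=\int_0^R\!\!\int_0^R\Gamma_0(r,s)\frac{\nu(s)}{\nu(r)}f(r)^2\dd r\dd s.
\end{align*}
Now use Lemma \ref{lem:layers}(b) and $2|f(r)f(s)|\le\frac{\nu(s)}{\nu(r)}f(r)^2+\frac{\nu(r)}{\nu(s)}f(s)^2$ to obtain
\begin{align}
\label{eq:radialA}
Q(\sigma)\ge\int_0^R\!\!\int_0^R\big(\Gamma_0(r,s)-|\Gamma_1(r,s)|\big)\frac{\nu(s)}{\nu(r)}f(r)^2\dd r\dd s.
\end{align}

\emph{Step 3: Radial functions in case \eqref{eq:caseB}.} With $\sigma,b\in C_c^\infty(B)$ as before, set
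\begin{align*}
\xi:=b/\rho_\infty,\qquad\sigma_0:=-\dv(x\rho_\infty),\qquad\sigma_2:=-\dv(x\rho_\infty\xi^2).
\end{align*}
Then $\sigma^2-\sigma_0\sigma_2=(r\rho_\infty\xi')^2\ge0$. Compactly supported radial vector fields $F,\tilde F$ are gradients, and hence
\begin{align}
\label{eq:gradients}
\int\dv F\;W*\dv\tilde F\dd x=-\int F\cdot(\Delta W*\tilde F)\dd x.
\end{align}
It follows that
\begin{align*}
Q(\sigma)-Q(\sigma_0,\sigma_2)\ge\frac12\iint\Delta W(x-y)\;x\cdot y\;\rho_\infty(x)\rho_\infty(y)\big(\xi(x)-\xi(y)\big)^2\dd x\dd y.
\end{align*}
If $k=2-d$, then $\Delta W$ is a point mass at the origin and the right-hand side vanishes. Otherwise $\Delta W=\kappa(k+d-2)|z|^{k-2}$ is radially decreasing. Then $\Delta W(x-y)-\Delta W(x+y)$ has the sign of $x\cdot y$, and symmetrization in $y\mapsto-y$ shows that the right-hand side is nonnegative.

It remains to compute $\psi_{\sigma_0}$. On $B$, we have $\omega\sigma_0=-d(m-1)U-x\cdot\nabla U$. Since $z\cdot\nabla W(z)-kW(z)$ is constant,
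\begin{align*}
W*\sigma_0(x)=-\int\nabla W(x-y)\cdot y\,\rho_\infty(y)\dd y=x\cdot\nabla U-kU+\mathrm{const}.
\end{align*}
So $\psi_{\sigma_0}=-(d(m-1)+k)U+\mathrm{const}$, and an integration by parts yields
\begin{align}
\label{eq:radialB}
Q(\sigma)\ge Q(\sigma_0,\sigma_2)=\big(d(m-1)+k\big)\int_B\frac{|x|\,|\nabla U|}{\rho_\infty}\,b^2\dd x.
\end{align}

\emph{Step 4: Conclusion.} Every radial $\sigma\in X$ is a limit in $X$ of radial functions from $C_c^\infty(B)\cap X$. The corresponding $b$ and $f$ converge in $L^2_{\mathrm{loc}}(0,R)$. By Fatou's lemma, \eqref{eq:radialA} or \eqref{eq:radialB} therefore holds for all radial $\sigma\in X$. In view of \eqref{eq:kernels} and $b(R)=0$, we conclude that $Q(\sigma)>0$ for radial $\sigma\neq0$.

By Lemma \ref{lem:compact}, $Q$ is represented on $X$ by a self-adjoint operator of the form identity plus compact. This operator commutes with reflections and annihilates the $\tau_i$. Suppose that it has an eigenfunction $\sigma$ with nonpositive eigenvalue that is orthogonal to all $\tau_i$. The odd part of $\sigma$ with respect to any hyperplane lies in the same eigenspace and is orthogonal to the $\tau_i$. It vanishes by Step 1. So $\sigma$ is radial, which is impossible.

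Hence $Q$ is coercive on $X/\operatorname{span}\{\tau_i\}$. Since $\int x_j\tau_i\dd x=M\delta_{ij}$, the space $X_0$ is a closed complement of $\operatorname{span}\{\tau_i\}$, and the claim follows.
\end{proof}

\subsection{The spectral gap}
The linearization of \eqref{eq:pde} is $\partial_t\sigma=\dv(\rho_\infty\nabla\psi_\sigma)$. Its dissipation and its spectral gap are
\begin{align}
\label{eq:gap}
I(\sigma):=\int_B\rho_\infty|\nabla\psi_\sigma|^2\dd x,\qquad\Lambda:=\inf_{\sigma\in X_0\setminus\{0\}}\frac{I(\sigma)}{Q(\sigma)},
\end{align}
where $I(\sigma):=\infty$ unless $\psi_\sigma\in W^{1,2}_{\mathrm{loc}}(B)$.

\begin{lemma}\label{lem:spectrum}
The form $I$ has discrete spectrum in the Hilbert space $(X_0,Q)$, and its lowest eigenvalue $\Lambda$ is positive. If $I(\sigma)<\infty$, then $\psi_\sigma$ can be approximated by functions from $C_c^\infty(\Rd)$ in the norm given by $\|\psi\|_*^2:=\int_B(\rho_\infty|\nabla\psi|^2+\omega^{-1}\psi^2)\dd x$.
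\end{lemma}
\begin{proof}
The form $I$ is lower semicontinuous, and it is finite on the dense subspace $C_c^\infty(B)\cap X_0$. For $0<\gamma<\min(\alpha,1)$, the classical Hardy inequality along rays and \eqref{eq:weights} give
\begin{align}
\label{eq:linhardy}
\int_B(R-|x|)^{-\gamma}\,\omega^{-1}\psi^2\dd x\le C\int_B\rho_\infty|\nabla\psi|^2\dd x+C\int_{B_{R/2}}\psi^2\dd x.
\end{align}
Let $I+Q$ be bounded along a sequence $(\sigma_j)$ in $X_0$. By \eqref{eq:linhardy} and Rellich's theorem, $(\psi_{\sigma_j})$ is relatively compact in $L^2(B;\omega^{-1}\dn x)$. So is $(W*\sigma_j)$, by Lemma \ref{lem:compact}. Hence $(\sigma_j)$ is relatively compact in $X$, and the spectrum is discrete. If $I(\sigma)=0$, then $\psi_\sigma$ is constant, so $Q(\sigma)=0$ and $\sigma=0$. Thus $\Lambda>0$.

Since $\rho_\infty$ is nonincreasing, the dilations $\psi\mapsto\psi(s\,\cdot)$, $\frac12\le s\le1$, are uniformly bounded on $L^2(B;\rho_\infty\dn x)$, and hence strongly continuous. Applying this to $\nabla\psi_\sigma$ and using \eqref{eq:linhardy}, we find $\|\psi_\sigma(s\,\cdot)-\psi_\sigma\|_*\to0$ as $s\uparrow1$. The functions $\psi_\sigma(s\,\cdot)$ lie in $W^{1,2}$ of a neighbourhood of $\cl$ and can be mollified.
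\end{proof}

\section{Convergence to equilibrium}\label{sec:conv}
We first compare the entropy with its principal part, and then with its dissipation. These two functional inequalities are combined with Section \ref{sec:support} to show that every solution eventually stays in the region where they hold.

\subsection{Decomposition of the entropy}
Given $K\ge\|\rho_\infty\|_{L^\infty}$ and $R_1\ge R$, let $\calK=\calK(K,R_1)$ be the set of densities $0\le\rho\le K$ with mass $M$, centre of mass zero and support in $\cl_{R_1}$. For $\rho\in\calK$ with pressure $p$, we write
\begin{align*}
\sigma:=\rho-\rho_\infty,\qquad\phi:=p-U,\qquad\ent(\rho):=\calH(\rho)-\calH(\rho_\infty).
\end{align*}
The principal entropy is
\begin{align*}
\lyp(\rho):=\int\ell\dd x,\qquad\text{where}\quad\ell:=\frac{\rho^m-\rho_\infty^m}{m-1}-U\sigma=\int_U^p(s-U)\dd(c_ms_+^\alpha)\ge0.
\end{align*}
Since $\int\sigma\dd x=0$, expansion of the interaction term gives $\ent=\lyp+\lyp_*$, which is \eqref{eq:decompose}. We shall also need the auxiliary density
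\begin{align*}
G:=\int_U^p(s-U)\,c_ms_+^\alpha\dd s\ge0.
\end{align*}

\begin{lemma}[Properties of $\lyp$]\label{lem:pointwise}
With a constant that depends only on $m$,
\begin{align}
\label{eq:pointwise}
\sigma^2\le C(p+|U|)^{\alpha-1}\ell,\qquad G+\rho\phi^2\le C(p+|U|)\,\ell.
\end{align}
Consequently, there is a $C=C(\calK)$ such that for all $\rho\in\calK$,
\begin{align}
\label{eq:Lcontrols}
\|\sigma\|_{L^1}^2+\int g^{-1}\sigma^2\dd x+\int\rho\,|\nabla W*\sigma|^2\dd x\le C\lyp(\rho).
\end{align}
\end{lemma}
\begin{proof}
Regard $\rho$, $\sigma=c_m(p^\alpha-U_+^\alpha)$, $\phi$, $\ell$ and $G$ as functions of $(p,U)\in[0,\infty)\times\R$. Both inequalities in \eqref{eq:pointwise} are homogeneous, so we may assume $p+|U|=1$. On this compact set, all five functions are continuous, and $\ell$ vanishes only at $(\frac12,\frac12)$ and $(0,-1)$. Near the first point, $\ell\simeq\phi^2$ and the left-hand sides are $O(\phi^2)$. Near the second, $\ell\simeq p^\alpha$ and they are $O(p^\alpha)$. This proves \eqref{eq:pointwise}.

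On $B_{R_1}$, we have $(p+|U|)^{\alpha-1}\le Cg$. For $\alpha\ge1$ this holds because $p$ is bounded, and for $\alpha<1$ because $|U|\simeq\big|R-|x|\big|$. This bounds the middle term in \eqref{eq:Lcontrols}. The other two bounds follow from $g\in L^1(B_{R_1})$ and Lemma \ref{lem:compact}.
\end{proof}

\begin{prop}[Coercivity]\label{prop:coercive}
There are $c,\delta_1>0$, depending on $\calK$, such that $\ent(\rho)\ge c\lyp(\rho)$ for all $\rho\in\calK$ with $\|\rho-\rho_\infty\|_{L^1}\le\delta_1$.
\end{prop}
\begin{proof}
Otherwise there are $\rho_j\in\calK$ with $\rho_j\to\rho_\infty$ in $L^1$ and almost everywhere, and $\ent(\rho_j)<\lyp(\rho_j)/j$. The numbers $\eps_j:=\lyp(\rho_j)^{1/2}$ are positive and tend to zero. By \eqref{eq:Lcontrols}, a subsequence of $\sigma_j/\eps_j$ converges weakly in $L^2(B_{R_1};g^{-1}\dn x)$ to some $\hat\sigma$ with zero mass and zero first moments.

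Outside $B$, we have $\ell_j\ge|U|\rho_j$. Hence $\int_{\Rd\setminus B}|U|\,|\sigma_j|/\eps_j\dd x\le\eps_j$, and $\hat\sigma$ vanishes there. Inside $B$, Taylor's formula gives $\ell_j=\frac12\omega_j\sigma_j^2$ with $\omega_j\to\omega$ almost everywhere. By Egorov's theorem and weak lower semicontinuity, $\frac12\|\hat\sigma\|_X^2\le1$. In particular $\hat\sigma\in X_0$. Finally, Lemma \ref{lem:compact} yields
\begin{align*}
0\ge\lim_{j\to\infty}\frac{\ent(\rho_j)}{\eps_j^2}=1+\frac12\int\hat\sigma\,W*\hat\sigma\dd x=\Big(1-\frac12\|\hat\sigma\|_X^2\Big)+\frac12Q(\hat\sigma).
\end{align*}
By Proposition \ref{prop:hessian}, the last two terms are nonnegative and cannot both vanish.
\end{proof}

\subsection{Dissipation}
For $0<\delta\le1$, let $\calN_\delta$ be the set of continuous densities $\rho$ with mass $M$ and centre of mass zero such that
\begin{align*}
\supp\rho\subset\cl_{R+\delta}\qquad\text{and}\qquad\|p-p_\infty\|_{L^\infty}\le\delta.
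\end{align*}
All these sets lie in one fixed $\calK$. Near $\partial B$, the positivity set of $\rho\in\calN_\delta$ may have holes and infinitely many components. The next estimate is all that we need to know about that region.

\begin{lemma}[Nonlinear Hardy inequality]\label{lem:hardy}
There are $\gamma,C>0$ such that for all $\delta\in(0,1]$ and $\rho\in\calN_\delta$,
\begin{align}
\label{eq:hardy}
\int_{B_{R+\delta}}\frac{\ell}{(R+2\delta-|x|)^\gamma}\dd x\le C\big(\lyp(\rho)+\dsp(\rho)\big).
\end{align}
\end{lemma}
\begin{proof}
Assume $\dsp(\rho)<\infty$. The flux that belongs to the principal entropy is
\begin{align*}
J_0:=\nabla\rho^m-\rho\nabla U=J(\rho)-\rho\nabla W*\sigma.
\end{align*}
It equals $\rho\nabla\phi$ on $\{\rho>0\}$ and vanishes almost everywhere else. By \eqref{eq:Lcontrols},
\begin{align}
\label{eq:frozen}
\dsp_0:=\int_{\{\rho>0\}}\rho|\nabla\phi|^2\dd x\le2\dsp(\rho)+C\lyp(\rho).
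\end{align}
As a function of $(p,U)$, the density $G$ satisfies $\partial_pG=\rho\phi$ and
\begin{align*}
\partial_pG+\partial_UG=\rho\phi-\int_U^pc_ms_+^\alpha\dd s=\ell.
\end{align*}
Moreover, $G$ is a linear combination of $\rho^{2m-1}$, $U\rho^m$ and $U_+^{\alpha+2}$. So it belongs to $W^{1,2}(\Rd)$, it is supported in $\cl_{R+\delta}$, and
\begin{align}
\label{eq:identity}
\nabla G=\phi J_0+\ell\,\nabla U.
\end{align}

Let $\zeta:=R+2\delta-|x|$ and $0<\gamma\le\frac12$. On $B_{R+\delta}$, we have $\zeta\ge\delta$ and $\zeta\ge\big|R-|x|\big|$, hence $p+|U|\le\delta+2|U|\le C\zeta$. Multiply \eqref{eq:identity} by $x\zeta^{-\gamma}$, integrate by parts, and use \eqref{eq:pointwise}:
\begin{align*}
\int|x|\,|\nabla U|\,\zeta^{-\gamma}\ell\dd x&=\int G\big(d\,\zeta^{-\gamma}+\gamma|x|\zeta^{-\gamma-1}\big)\dd x+\int\zeta^{-\gamma}\phi\,x\cdot J_0\dd x\\
&\le C\lyp(\rho)+C\gamma\int\zeta^{-\gamma}\ell\dd x+C\,\dsp_0^{1/2}\lyp(\rho)^{1/2}.
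\end{align*}
Here all integrals extend over $B_{R+\delta}$, and $C$ is independent of $\gamma$ and $\delta$. The factor $|x||\nabla U|$ is bounded from below for $R/2\le|x|\le R+1$, and $\zeta^{-\gamma}$ is bounded on $B_{R/2}$. For small $\gamma$, the middle term can therefore be absorbed, and \eqref{eq:hardy} follows from \eqref{eq:frozen}.
\end{proof}

\begin{lemma}[Linearization]\label{lem:linearization}
Let $\rho_j\in\calN_{\delta_j}$ with $\delta_j\to0$, and let $\eps_j^2:=\lyp(\rho_j)+\dsp(\rho_j)\in(0,\infty)$. Then there are a subsequence and a $\hat\sigma\in X_0$ such that
\begin{align}
\label{eq:limits}
\frac{\lyp(\rho_j)}{\eps_j^2}\to\frac12\|\hat\sigma\|_X^2,\qquad\frac{\ent(\rho_j)}{\eps_j^2}\to\frac12Q(\hat\sigma),\qquad\liminf_{j\to\infty}\frac{\dsp(\rho_j)}{\eps_j^2}\ge I(\hat\sigma).
\end{align}
Moreover, $\sigma_j/\eps_j\to\hat\sigma$ and $J(\rho_j)/\eps_j\to\mathbf 1_B\,\rho_\infty\nabla\psi_{\hat\sigma}$ in the sense of distributions on $\Rd$.
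\end{lemma}
\begin{proof}
By \eqref{eq:Lcontrols}, we may assume that $\sigma_j/\eps_j\rightharpoonup\hat\sigma$ in $L^2(B_{R+1};g^{-1}\dn x)$. The limit vanishes outside $B$ and has zero mass and zero first moments. By Lemma \ref{lem:compact}, $\lyp_*(\rho_j)/\eps_j^2\to\frac12\int\hat\sigma\,W*\hat\sigma\dd x$, and $\nabla W*\sigma_j/\eps_j\to\nabla W*\hat\sigma$ in $L^2(B)$.

Fix $r<R$. On $B_r$, the densities $\rho_j$ converge uniformly to $\rho_\infty\ge\rho_\infty(r)>0$. Thus $\phi_j=(\omega+o(1))\sigma_j$ and $\ell_j=\frac12(\omega+o(1))\sigma_j^2$ uniformly on $B_r$. By \eqref{eq:frozen}, $\phi_j/\eps_j$ is bounded in $W^{1,2}(B_r)$. It therefore converges to $\omega\hat\sigma$, weakly in this space and strongly in $L^2(B_r)$. It follows that
\begin{align*}
\eps_j^{-2}\int_{B_r}\ell_j\dd x\to\frac12\int_{B_r}\omega\hat\sigma^2\dd x,\qquad\frac{J(\rho_j)}{\eps_j\rho_j}\rightharpoonup\nabla\psi_{\hat\sigma}\quad\text{in $L^2(B_r)$}.
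\end{align*}
Outside $B_r$, Lemma \ref{lem:hardy} and the Cauchy-Schwarz inequality give
\begin{align*}
\eps_j^{-2}\int_{|x|>r}\ell_j\dd x\le C(R+2\delta_j-r)^\gamma,\qquad\eps_j^{-1}\int_{|x|>r}|J(\rho_j)|\dd x\le\bigg(\int_{|x|>r}\rho_j\dd x\bigg)^{1/2}.
\end{align*}
All claims follow on letting first $j\to\infty$ and then $r\uparrow R$.
\end{proof}

\begin{prop}[Entropy dissipation inequality]\label{prop:eep}
For each $\lambda\in(0,\Lambda)$, there is a $\delta>0$ such that
\begin{align}
\label{eq:eep}
\dsp(\rho)\ge2\lambda\,\ent(\rho)\quad\text{for all $\rho\in\calN_\delta$}.
\end{align}
\end{prop}
\begin{proof}
Otherwise there are $\rho_j\in\calN_{1/j}$ with $\dsp(\rho_j)<2\lambda\ent(\rho_j)$. In particular $\rho_j\neq\rho_\infty$, so Lemma \ref{lem:linearization} applies. It gives $\Lambda Q(\hat\sigma)\le I(\hat\sigma)\le\lambda Q(\hat\sigma)$, and hence $\hat\sigma=0$. By \eqref{eq:limits}, both $\lyp(\rho_j)$ and $\ent(\rho_j)$ are $o(\eps_j^2)$. Then $\dsp(\rho_j)=o(\eps_j^2)$ as well, which contradicts the definition of $\eps_j$.
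\end{proof}

\subsection{Bounds near equilibrium}
We return to the evolution. Fix a radius $r_0<R$ such that $\int_{B_{r_0}}\rho_\infty\dd x>M/2$.

\begin{lemma}[Lyapunov stability]\label{lem:stable}
Let $K\ge\|\rho_\infty\|_{L^\infty}$ and $R_0\ge R$. There are $\delta_0,C>0$ such that every solution with $\rho\le K$, $\supp\rho_0\subset\cl_{R_0}$ and $\|\rho_0-\rho_\infty\|_{L^1}\le\delta_0$ satisfies
\begin{align}
\label{eq:stable}
\supp\rho(t)\subset\cl_{R_0+1},\qquad\|\rho(t)-\rho_\infty\|_{L^1}^2\le C\ent(\rho(t))\le C\ent(\rho_0)\quad\text{for all $t\ge0$}.
\end{align}
\end{lemma}
\begin{proof}
Set $R_1:=R_0+1+h_0$, with $h_0$ from \eqref{eq:speed}, and $\calK:=\calK(K,R_1)$. The entropy is Lipschitz continuous on $\calK$ with respect to the $L^1$ norm, so $\ent(\rho_0)\le C\delta_0$.

Suppose that the bound on the support holds on $[0,n]$ for some integer $n\ge0$. By \eqref{eq:speed}, $\rho(t)\in\calK$ on $[0,n+1]$. As long as $\|\rho(t)-\rho_\infty\|_{L^1}\le\delta_1$, the second part of \eqref{eq:stable} follows from \eqref{eq:Lcontrols}, Proposition \ref{prop:coercive} and \eqref{eq:energy}. For small $\delta_0$, it improves the bound to $\delta_1/2$. By continuity in $L^1$, it holds on all of $[0,n+1]$.

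Now apply Corollary \ref{cor:barrier} on $[0,n+1]$ with $L=R_0$ and $\eps=C\delta_0^{1/2}$. If $\delta_0$ is small, independently of $n$, its hypotheses are met and $h\le1$. This completes the induction.
\end{proof}

\begin{lemma}[From $L^1$ to uniform bounds]\label{lem:upgrade}
Let $K>0$, $R_1\ge R$ and $t_0>0$. There are $T,C,\vartheta,\bar\eps>0$ with the following property. If a solution satisfies $\rho\le K$, \eqref{eq:bounded} and $\|\rho(t)-\rho_\infty\|_{L^1}\le\eps\le\bar\eps$ for all $t\ge0$, then
\begin{align*}
\|\rho(t)-\rho_\infty\|_{L^\infty}\le C\eps^\vartheta\quad\text{for $t\ge t_0$},\qquad\supp\rho(t)\subset\cl_{R+C\eps^\vartheta}\quad\text{for $t\ge T$}.
\end{align*}
If $\supp\rho_0\subset\cl_R$, the inclusion holds for all $t\ge0$.
\end{lemma}
\begin{proof}
Both $\rho(t)$ and $\rho_\infty$ obey a bound of the form \eqref{eq:holder}, so the first estimate follows by interpolation between $L^1$ and $C^{0,\beta}$. The second is Corollary \ref{cor:barrier} with $L=R$.
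\end{proof}

\subsection{Exponential decay for large times}
\begin{proof}[Proof of Theorem \ref{thm:convergence}]
By Theorem \ref{thm:support}, it suffices to treat a solution that satisfies \eqref{eq:bounded}. The entropy is bounded from below along it. By \eqref{eq:energy}, there are $t_j\to\infty$ with
\begin{align*}
\|J(\rho(t_j))\|_{L^1}^2\le M\dsp(\rho(t_j))\to0.
\end{align*}
By \eqref{eq:holder} and \eqref{eq:bounded}, a subsequence of $\rho(t_j)$ converges uniformly. Its limit $\rho_\infty$ has mass $M$, centre of mass zero and vanishing flux, so it is a stationary state. By Lemma \ref{lem:spectrum}, $\Lambda(\rho_\infty)>0$.

Since $\ent(\rho(t_j))\to0$, the entropy $\ent(\rho(t))$ decreases to zero. Lemma \ref{lem:stable}, applied from time $t_j$ on for one large $j$, gives
\begin{align*}
\|\rho(t)-\rho_\infty\|_{L^1}^2\le C\ent(\rho(t))\to0.
\end{align*}
Let $\lambda\in(0,\Lambda)$ and take $\delta$ from Proposition \ref{prop:eep}. By Lemma \ref{lem:upgrade}, applied from a late time on, $\rho(t)\in\calN_\delta$ for all large $t$. Then \eqref{eq:energy}, \eqref{eq:eep} and Gronwall's lemma yield $\ent(\rho(t))\le Ce^{-2\lambda t}$. This bounds the last two terms in \eqref{eq:theclaim}. For the first, \eqref{eq:length} gives
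\begin{align*}
\W_2(\rho(t),\rho_\infty)\le\sum_{n=0}^\infty\bigg(\int_{t+n}^{t+n+1}\dsp(\rho(s))\dd s\bigg)^{1/2}\le\sum_{n=0}^\infty\ent(\rho(t+n))^{1/2}\le Ce^{-\lambda t}.
\end{align*}

Finally, apply Lemma \ref{lem:upgrade} from time $t/2$ on, with $\eps=Ce^{-\lambda t/2}$. This gives the uniform estimate and the outer inclusion in \eqref{eq:theclaim2}. The inner inclusion follows from the uniform estimate and \eqref{eq:weights}, after diminishing $\lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(a)]
We may enlarge $K$ and $R_0$. For small $\delta_0$, Lemma \ref{lem:stable} gives \eqref{eq:bounded}. By Lemma \ref{lem:upgrade}, the solution eventually stays in the set $\calN_\delta$ on which \eqref{eq:eep} holds with $\lambda=\Lambda/2$. Hence $\ent(\rho(t))\to0$, and $\rho(t)\to\rho_\infty$ in $L^1$ by \eqref{eq:stable}. Now Theorem \ref{thm:convergence} applies, with this limit.
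\end{proof}

\subsection{Optimality of the rate}
To prove Theorem \ref{thm:local}(b), we show that a solution which starts close to the slowest eigenspace keeps a fixed share of its entropy there.

Let $\sigma^1,\dots,\sigma^n$ be a $Q$-orthonormal basis of the eigenspace of $\Lambda$, and let $\Lambda'>\Lambda$ be the next eigenvalue. For $\hat\sigma\in X_0$ with $I(\hat\sigma)<\infty$, the coordinates $\hat a_i:=\int_B\psi_{\sigma^i}\hat\sigma\dd x=Q(\sigma^i,\hat\sigma)$ satisfy
\begin{align}
\label{eq:linear}
\int_B\rho_\infty\nabla\psi_{\sigma^i}\cdot\nabla\psi_{\hat\sigma}\dd x=\Lambda\hat a_i,\qquad\Lambda|\hat a|^2+\Lambda'\big(Q(\hat\sigma)-|\hat a|^2\big)\le I(\hat\sigma).
\end{align}
Given $\lambda>\Lambda$, fix $\eta\in(0,\frac12)$ with
\begin{align}
\label{eq:eta}
\Lambda<(1-\eta)\lambda,\qquad(1-2\eta)(\Lambda+\Lambda')\ge2\Lambda.
\end{align}
For a small $\eta_1>0$, choose $\chi_i\in C_c^\infty(\Rd)$ with $\|\chi_i-\psi_{\sigma^i}\|_*\le\eta_1$, using Lemma \ref{lem:spectrum}. Define vectors $\ba(\rho),\dot\ba(\rho)\in\R^n$ by
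\begin{align*}
\ba_i(\rho):=\int\chi_i(\rho-\rho_\infty)\dd x,\qquad\dot\ba_i(\rho):=-\int\nabla\chi_i\cdot J(\rho)\dd x.
\end{align*}
Along a solution, $\dot\ba$ is the time derivative of $\ba$.

\begin{lemma}\label{lem:cone}
For every sufficiently small $\eta_1$, there is a $\delta>0$ such that on $\calN_\delta\cap\{\dsp<\infty\}$,
\begin{align}
\label{eq:cone}
2\ba\cdot\dot\ba\ge-2\Lambda|\ba|^2-\eta\dsp,\qquad\Lambda|\ba|^2+\Lambda'\big(2\ent-|\ba|^2\big)\le(1+\eta)\dsp.
\end{align}
\end{lemma}
\begin{proof}
Suppose that one of these inequalities fails along a sequence $\rho_j\in\calN_{1/j}$, and apply Lemma \ref{lem:linearization}. By Propositions \ref{prop:coercive} and \ref{prop:eep}, $\lyp(\rho_j)\le C\dsp(\rho_j)$ for large $j$. So we may assume that $\dsp(\rho_j)/\eps_j^2$ tends to a limit $D\ge c$, where $c>0$ is independent of $\eta_1$. Moreover, $I(\hat\sigma)\le D\le1$ and $\|\hat\sigma\|_X^2\le2$.

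By the first relation in \eqref{eq:linear}, the vectors $\ba(\rho_j)/\eps_j$ and $\dot\ba(\rho_j)/\eps_j$ converge to $\hat a+O(\eta_1)$ and $-\Lambda\hat a+O(\eta_1)$. Divide the violated inequality by $\eps_j^2$ and pass to the limit, using the second relation in \eqref{eq:linear}. In either case, $\eta c\le\eta D\le C\eta_1$. This is false for small $\eta_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(b)]
Take $\hat\sigma\in C_c^\infty(B)\cap X_0$ close to $\sigma^1$ in $X$. For small $\eps>0$, let $\rho$ be a solution with $\rho_0=\rho_\infty+\eps\hat\sigma$, bounded independently of $\eps$. Since $\ent(\rho_0)=\frac{\eps^2}2Q(\hat\sigma)+o(\eps^2)$ and $\eta_1$ is small, we may assume that
\begin{align*}
\ent(\rho_0)\le\tfrac35\eps^2,\qquad|\ba(\rho_0)|\ge\tfrac9{10}\eps.
\end{align*}
By part (a), $\rho(t)\to\rho_\infty$, so $\int_0^\infty\dsp\dd t\le\eps^2$. As $|\dot\ba|\le C\dsp^{1/2}$, there is a $t_0>0$, independent of $\eps$, with $|\ba(\rho(t_0))|\ge\frac45\eps$. Thus $y:=|\ba|^2-\ent$ is positive at time $t_0$. By Lemmas \ref{lem:stable} and \ref{lem:upgrade}, $\rho(t)\in\calN_\delta$ for all $t\ge t_0$ if $\eps$ is small enough.

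Note that $2\ent-|\ba|^2=|\ba|^2-2y$ and $1-\eta\ge(1-2\eta)(1+\eta)$. From \eqref{eq:energy}, \eqref{eq:cone} and \eqref{eq:eta}, we obtain for almost every $t\ge t_0$ that
\begin{align*}
\frac{\dn y}{\dn t}\ge-2\Lambda|\ba|^2+(1-\eta)\dsp\ge-2\Lambda|\ba|^2+(1-2\eta)\big((\Lambda+\Lambda')|\ba|^2-2\Lambda'y\big)\ge-2(1-2\eta)\Lambda'y.
\end{align*}
So $y$ remains positive. Consequently, $z:=|\ba|^2-\eta\ent$ satisfies $(1-\eta)|\ba|^2\le z\le|\ba|^2$ and
\begin{align*}
\frac{\dn z}{\dn t}\ge-2\Lambda|\ba|^2\ge-\frac{2\Lambda}{1-\eta}\,z.
\end{align*}
By \eqref{eq:eta}, $e^{\lambda t}|\ba(\rho(t))|\to\infty$. The $\chi_i$ are bounded and Lipschitz continuous, and \eqref{eq:stable} holds. Hence $|\ba|$ is bounded by a multiple of each of the three terms in \eqref{eq:theclaim}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:layers}}\label{app:layers}
Both sides of the two identities are continuous with respect to convergence of $W$ in $W^{1,1}_{\mathrm{loc}}(\Rd)$. We may therefore assume that $W$ is smooth and radial. For $r,s>0$, define the radial Lipschitz functions
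\begin{align*}
A_0(z):=|B_r\cap(z+B_s)|,\qquad A_1(z):=\int_{B_r\cap(z+B_s)}x\cdot(x-z)\dd x.
\end{align*}
We claim that, for almost every $t=|z|$,
\begin{align}
\label{eq:lens}
A_0'(t)=-S(r,s,t),\qquad A_1'(t)=-\frac{r^2+s^2-t^2}2\,S(r,s,t).
\end{align}
If $t<|r-s|$ or $t>r+s$, the intersection is the smaller ball or is empty, and both functions are locally constant.

Let now $|r-s|<t<r+s$, $z=te_1$ and $y:=x-z$. The spheres meet in the rim of a disc $\Sigma$ of radius $q$ in the plane $\{x_1=c\}$, where $c=(r^2-s^2+t^2)/(2t)$ and $q^2=r^2-c^2$. This disc divides the intersection into the caps
\begin{align*}
E_r:=\{|x|<r,\ x_1>c\},\qquad E_s:=\{|y|<s,\ x_1<c\}.
\end{align*}
As $t$ varies, only the spherical part $\Sigma_s$ of $\partial E_s$ moves. Its outer normal is $y/s$, and its normal velocity is $y_1/s$. Hence $A_0'=\int_{\Sigma_s}y_1/s=-|\Sigma|=-S$. Similarly, by the divergence theorem for the field $y_1x$ on $E_s$,
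\begin{align*}
A_1'=-\int_{E_r\cup E_s}x_1\dd x+\int_{\Sigma_s}y_1\,x\cdot\frac ys=-\int_{E_r}x_1\dd x+d\int_{E_s}y_1\dd x-c(c-t)S.
\end{align*}
Write $x_1=-\frac12\partial_1(r^2-|x|^2)$ and $y_1=-\frac12\partial_1(s^2-|y|^2)$. With $x=(x_1,x')$, this gives
\begin{align*}
\int_{E_r}x_1\dd x=-\int_{E_s}y_1\dd x=\frac12\int_{|x'|<q}(q^2-|x'|^2)\dd x'=\frac{q^2S}{d+1}.
\end{align*}
Thus $A_1'=-(q^2+c^2-ct)S=-(r^2-ct)S$, which proves \eqref{eq:lens}.

For part (a), the divergence theorem and \eqref{eq:lens} yield
\begin{align*}
|\partial B_r|\,(W*\mathbf 1_{B_s})'(r)=\int_{B_r}\Delta W*\mathbf 1_{B_s}\dd x=\int\Delta W\,A_0\dd z=-\int W'A_0'\dd z=\Gamma_0(r,s).
\end{align*}
In the same way,
\begin{align*}
\int_{B_r}\!\int_{B_s}\Delta W(x-y)\;x\cdot y\dd y\dd x=\int\Delta W\,A_1\dd z=rs\,\Gamma_1(r,s).
\end{align*}
Part (b) follows by inserting $F=\tilde F=xb=-\int_0^\infty b'(r)\,x\mathbf 1_{B_r}\dd r$ into \eqref{eq:gradients}. \qed

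\end{document}
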